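# Sharp doubly exponential stability of analytic elliptic equilibria

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that near a generic real-analytic elliptic equilibrium with Diophantine exponent $\tau$, orbits starting at distance $r$ are stable for a time $\exp\exp\big(c\,r^{-2/(\tau+1)}|\log r|\big)$. The best previous bound was $\exp\exp\big(c\,r^{-1/(\tau+1)}\big)$. For every $n\ge3$ and $\tau>n-1$ we construct analytic examples in $n$ degrees of freedom, with positive definite twist, showing that the new bound is optimal up to the constant $c$.

## 1. Introduction

Let $n\ge2$, $z=(x,y)\in\mathbb R^{2n}$, $I_j=(x_j^2+y_j^2)/2$ and $\|z\|=\max_j(|x_j|^2+|y_j|^2)^{1/2}$. We consider real-analytic Hamiltonians
$$H=\omega\cdot I+O(\|z\|^3).\tag{1}$$
Let $T(r)$ be the supremum of the times $T$ such that $\|z(0)\|\le r$ implies $\|z(t)\|\le2r$ for $|t|\le T$.

We write $|k|$ for the $\ell^1$ norm of an integer vector and $|\cdot|_2$ for the Euclidean norm. The vector $\omega$ is *non-resonant* if $k\cdot\omega\neq0$ for all $k\in\mathbb Z^n\setminus\{0\}$. It belongs to $\mathrm{DC}(\tau)$ if $|k\cdot\omega|\ge\gamma|k|^{-\tau}$ for some $\gamma>0$ and all such $k$.

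Put $m_0=\lfloor(n^2+4)/2\rfloor$. Following [BFN], a polynomial $Q_0(I)$ with terms of degrees $2,\dots,m_0$ is *stably steep* if there are $c_0,\xi_0>0$ such that
$$\max_{0\le t\le\xi}\ \min_{v\in V,\ |v|_2=t}|\pi_V\nabla Q(v)|_2>c_0\,\xi^{m_0-1}\qquad(0<\xi\le\xi_0)$$
for every such polynomial $Q$ near $Q_0$ and every subspace $0\ne V\subsetneq\mathbb R^n$. Here $\pi_V$ is the orthogonal projection.

We call $H$ stably steep if $\omega$ is non-resonant and the terms of degrees $2,\dots,m_0$ of its Birkhoff normal form are stably steep. For fixed $\omega$, this holds on an open dense set of full measure in a space of finite jets [BFN]. It also holds whenever the twist, that is, the quadratic part of the normal form, is definite.

### Previous results

For $\omega\in\mathrm{DC}(\tau)$, the classical estimate is $T(r)\ge\exp(cr^{-1/(\tau+1)})$ [GDFGS]. Morbidelli and Giorgilli [MG] obtained a second exponential under a convexity assumption by adding Nekhoroshev's theorem. Bounemoura [B] replaced convexity by a prevalent condition on the formal normal form.

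Niederman [N] proved that for every $H$, and almost every $Q(I)$ in a Hilbert brick of power series, $H+Q$ is stable for a time $\exp\exp(c|\log r|^{1+a})$, with $a>0$.

The best known bound is due to Bounemoura, Fayad and Niederman [BFN]. If $H$ is stably steep and $\omega\in\mathrm{DC}(\tau)$, then
$$T(r)\ge\exp\exp\big(c\,r^{-1/(\tau+1)}\big).\tag{2}$$
Here $r$ is the distance to the origin, so the actions have size $r^2$. (The introduction of [N] quotes the classical estimates without making this distinction.)

Question 2 of [BFN] asks whether (2) is essentially optimal. Fayad and Krikorian [FK, §4.3] ask for a Diophantine elliptic equilibrium with positive definite twist that is no more than doubly exponentially stable.

Fayad and Sauzin [FS] obtained such an upper bound for invariant tori in the Gevrey class. Lyapunov unstable analytic equilibria were constructed by Fayad [F], with degenerate twist. Fayad, Paradela, Saprykina and Seara [FPSS] constructed them with non-degenerate normal form for $n\ge5$. Their main theorems do not bound the escape time.

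### New results

Define
$$\kappa_\omega(s)=\min\{|k|:\ k\in\mathbb Z^n\setminus\{0\},\ |k\cdot\omega|\le s|k|\}.$$
If $\omega$ is non-resonant, then $\kappa_\omega(s)\to\infty$ as $s\to0$. If $\omega\in\mathrm{DC}(\tau)$, then $\kappa_\omega(s)\ge(\gamma/s)^{1/(\tau+1)}$.

**Theorem A.** *Let $H$ be stably steep. There are $c,C>0$ such that, for small $r$, every solution with $\|z(0)\|\le r$ satisfies*
$$|I(t)-I(0)|_2\le Cr^3\qquad\text{for }|t|\le\exp\big(r^{-c\,\kappa_\omega(Cr^2)}\big).$$
*In particular, if $\omega\in\mathrm{DC}(\tau)$, then for some $c'>0$*
$$T(r)\ge\exp\exp\big(c'\,r^{-2/(\tau+1)}|\log r|\big).\tag{3}$$

This gives the following improvement of the main theorem of [N].

**Corollary 1.** *Let $H$ be any Hamiltonian of the form (1). For Lebesgue-almost every polynomial $Q(I)$ with terms of degrees $1,\dots,m_0$, and for almost every $Q$ in the Hilbert brick of [N], the following holds. For each $\vartheta<1-1/n$ and all small $\varrho$, the solutions of $H+Q$ with $|I(0)|_2\le\varrho$ satisfy*
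$$|I(t)-I(0)|_2\le C\varrho^{3/2}\qquad\text{for }|t|\le\exp\exp\big(\varrho^{-1/n}|\log\varrho|^{\vartheta}\big).$$

Our second theorem is a matching upper bound.

**Theorem B.** *Let $n\ge3$ and let $d\ge9$ be an integer. Let $\omega$ be non-resonant with $\omega_1\omega_2>0>\omega_1\omega_3$, and put $\omega'=(\omega_1,\omega_2)$. Let $k^{(j)}\in\mathbb Z^2$ be primitive vectors such that*
$$K_j=|k^{(j)}|,\qquad \rho_j=|k^{(j)}\cdot\omega'|/K_j\qquad\text{satisfy}\qquad K_j^2\rho_j\to0.$$
*Then there are $C>0$ and a real-analytic Hamiltonian*
$$H=\omega\cdot I+\tfrac12|I|_2^2+O(\|z\|^{2d})$$
*such that, for infinitely many $j$, some $r_j$ with $\rho_j\le r_j^2\le C\rho_j$ satisfies $T(r_j)\le\exp\big(r_j^{-CK_j}\big)$.*

**Corollary 2.** *For every $n\ge3$ and $\tau>n-1$ there is a real-analytic $H$, with $\omega\in\mathrm{DC}(\tau)$ and positive definite twist, such that*
$$0<\liminf_{r\to0}\frac{\log\log T(r)}{r^{-2/(\tau+1)}\,|\log r|}<\infty.$$

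Thus (2) is not optimal, while both the power and the logarithm in (3) are. This answers Question 2 of [BFN] and provides the examples requested in [FK].

After relabelling, Theorem B applies to almost every $\omega$ whose entries do not all have the same sign. For these frequencies it gives examples with $T(r_j)\le\exp\exp(Cr_j^{-1}|\log r_j|)$. We do not prove that the exponent in Corollary 1 is optimal for almost every frequency, nor that the upper bound is generic among all Hamiltonians.

**Sources of the methods.** Theorem A follows the two-step strategy of [MG], with a new first step. We normalize on a complex region where the actions have size $r^2$ but the coordinates may be much larger than $r$. Normalization near complex level sets of the actions appears in Stolovitch [St]. For area-preserving twist maps, Krikorian [K] found the corresponding exponent, up to an arbitrarily small loss, for the measure of the complement of the invariant curves. Evidence that the classical truncation order is too small was given in [EGC].

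As in [FPSS], the proof of Theorem B creates a resonance, splits its separatrices and couples a third oscillator. It draws on ideas of Zehnder [Z], Moeckel [M] and Gelfreich–Turaev [GT]. In [F, FPSS], extra conserved actions serve as small parameters. We use the energy instead, which allows $n=3$, and we make every step quantitative.

## 2. A normal form with two radii

Put $\zeta_j=(x_j-iy_j)/\sqrt2$ and $\bar\zeta_j=(x_j+iy_j)/\sqrt2$, regarded as independent complex variables. Then $I_j=\zeta_j\bar\zeta_j$, and $\zeta_j=\sqrt{I_j}e^{i\theta_j}$ at real points. The Poisson bracket is
$$\{F,G\}=i\sum_j(\partial_{\zeta_j}F\,\partial_{\bar\zeta_j}G-\partial_{\bar\zeta_j}F\,\partial_{\zeta_j}G).$$
For $k\in\mathbb Z^n$ let $Z_k=\prod_{k_j>0}\zeta_j^{k_j}\prod_{k_j<0}\bar\zeta_j^{-k_j}$. Every monomial is uniquely of the form $I^mZ_k$, and we call $k$ its *harmonic*. We have $\{Z_k,h(I)\}=i(k\cdot\nabla h)Z_k$.

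Given $\rho>0$, $R\ge\sqrt\rho$ and $0\le s\le1$, define
$$\Big\|\sum F_{m,k}I^mZ_k\Big\|_s=\sum|F_{m,k}|\,\rho^{|m|}R^{|k|}e^{-s(2|m|+|k|)}.$$
This norm is submultiplicative because $\rho\le R^2$. Let $D_s$ be the polydisc $|\zeta_j|,|\bar\zeta_j|<\sqrt\rho\,e^{-s}$. If all harmonics of $F$ satisfy $|k|\ge K\ge0$, then
$$\sup_{D_s}|F|\le(\sqrt\rho/R)^K\|F\|_s.\tag{4}$$

The bracket of two monomials $M,M'$ has the form $i\sum_jc_jMM'/I_j$, with $\sum|c_j|\le\deg M\cdot\deg M'$. Division by $I_j$ multiplies the weight by at most $e^2/\rho$. Since $te^{-\delta t}\le1/(e\delta)$, we obtain
$$\|\{F,G\}\|_s\le\frac{\|F\|_{s-\delta}\|G\|_{s-\delta'}}{\rho\,\delta\,\delta'}.$$
Let $\mathcal L=\{\cdot,\chi\}$. Apply this inequality in $l$ equal steps from $s+\delta/2$ to $s+\delta$, and use $l^l\le e^ll!$. This gives
$$\|\mathcal L^lF\|_{s+\delta}\le l!\,t^l\|F\|_s,\qquad t=\frac{4e\|\chi\|_s}{\rho\delta^2}.\tag{5}$$

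A function is called *even* if it is invariant under $(x,y)\mapsto(x,-y)$. Let $\Pi$ be the projection onto the harmonics $0<|k|<K$.

**Proposition 3.** *Let $h(I)$ be a real polynomial with $\nabla h(0)=\omega$. There is $C_h$ such that the following holds for small $\rho$ and any $R\ge\sqrt\rho$. Let $K$ be an integer with $1\le K\le\min(\kappa_\omega(C_h\rho),1/\rho)$, and let $f$ be real with $\|f\|_0\le\epsilon\le\rho^8$. Then there is a real symplectic map $\Phi:D_\rho\to D_0$, with $|\Phi-\mathrm{id}|\le\rho^4$, such that*
$$(h+f)\circ\Phi=h+(1-\Pi)f+f',\qquad\|f'\|_\rho\le\rho^{-7}\epsilon^2,\qquad\|\Pi f'\|_\rho\le\rho^K\epsilon.$$
*If $f$ is even, then $\Phi$ commutes with $(x,y)\mapsto(x,-y)$.*

*Proof.* Choose $C_h\ge2$ so that $\|\partial_jh-\omega_j\|_0\le C_h\rho/2$ for all $j$. For $0<|k|<K$ we have $|k\cdot\omega|>C_h\rho|k|$. A Neumann series then gives $\|(k\cdot\nabla h)^{-1}\|_0\le1/\rho$.

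Put $\delta=\rho^2$ and $f_0=f$. We construct $f_j$, for $j\le K$, with
$$\|f_j\|_{j\delta}\le2\epsilon,\qquad\|\Pi f_j\|_{j\delta}\le\rho^j\epsilon.$$
Given $f_j$, divide each harmonic of $\Pi f_j$ by $ik\cdot\nabla h$. This gives a real $\chi_j$ with $\{\chi_j,h\}=\Pi f_j$ and $\|\chi_j\|_{j\delta}\le\rho^{j-1}\epsilon$. In (5) we have $t\le4e\rho^{j-6}\epsilon\le1/2$. With $\mathcal L=\{\cdot,\chi_j\}$,
$$e^{\mathcal L}(h+f_j)=h+f_{j+1},\qquad f_{j+1}=(1-\Pi)f_j+g_j,$$
where
$$g_j=\sum_{l\ge1}\Big(\frac{\mathcal L^lf_j}{l!}-\frac{\mathcal L^l\Pi f_j}{(l+1)!}\Big).$$
By (5),
$$\|g_j\|_{(j+1)\delta}\le8t\epsilon\le\tfrac12\rho^{j-7}\epsilon^2\le\tfrac12\rho^{j+1}\epsilon.$$
This closes the induction. Since $K\delta\le\rho$, it also gives both bounds for $f'=f_K-(1-\Pi)f$.

By Cauchy's estimate, the vector field of $\chi_j$ is $O(\rho^{j-7/2}\epsilon)=O(\rho^{j+9/2})$ on $D_{(j+1/2)\delta}$. This is much smaller than $\sqrt\rho\,\delta$. So its time-one map sends $D_{(j+1)\delta}$ into $D_{j\delta}$ and acts on functions as $e^{\mathcal L}$. Let $\Phi$ be the composition of these maps. The displacements add up to at most $\rho^4$.

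Finally, if $f_j$ is even then $\chi_j$ is odd, so its flow commutes with the reflection. ∎

## 3. Proofs of Theorem A and Corollary 1

We use two results from [BFN, §1.5], with the numbering of the arXiv version.

**(F1)** The polynomials that are not stably steep lie in a semialgebraic set of positive codimension.

**(F2)** (Theorem D there.) Let $h$ and $W$ be real holomorphic on $\{\max_j|I_j|<r^2/2\}$ and $\{\|z\|<r\}$ respectively. Assume that $\nabla h$ and $\nabla^2h$ are bounded by $C_0$, and that $\|X_W\|\le\varepsilon$. Assume that at real points $|\nabla h|_2\ge c_0$ and
$$\max_{0\le t\le\xi}\ \min_{v\in V,\ |v|_2=t}\big|\pi_V\big(\nabla h(I+v)-\nabla h(I)\big)\big|_2>c_0\xi^p\qquad(0<\xi\le\xi_0)\tag{6}$$
for every subspace $0\neq V\subsetneq\mathbb R^n$. Then there are $a,r_*,c_1,c_2>0$, depending only on $n,p,c_0,C_0$, with the following property. If $r\le r_*$ and $(r\varepsilon)^a\le c_1\min(\xi_0,r^2)$, then the solutions of $h+W$ starting in $\|z\|<r/2$ satisfy
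$$|I(t)-I(0)|_2\le c_2(r\varepsilon)^a\qquad\text{for }|t|\le\exp\big((r\varepsilon)^{-a}\big).$$

**Proof of Theorem A.** A Birkhoff transformation $\Psi=\mathrm{id}+O(\|z\|^2)$ of fixed order gives $H\circ\Psi=h(I)+f$, with $h$ a polynomial and $f=O(\|z\|^{8(m_0+9)})$. Take
$$\rho=100r^2,\qquad R=\rho^{1/8},\qquad\epsilon=\rho^{m_0+8}.$$
For small $r$ we have $\|f\|_0\le CR^{8(m_0+9)}\le\epsilon$.

Dirichlet's theorem gives $\kappa_\omega(s)\le C_\omega/s$ for small $s$. So Proposition 3 applies with $K=\kappa_\omega(\max(C_h,C_\omega)\rho)$. Write
$$H\circ\Psi\circ\Phi=\hat h(I)+W,$$
where $\hat h$ is the zero harmonic. By (4), and since $\sqrt\rho/R\le r^{1/2}$,
$$\sup_{D_\rho}|W|\le\rho^K\epsilon+2\epsilon(\sqrt\rho/R)^K\le3\epsilon\,r^{K/2}.$$
Hence $\|X_W\|\le\varepsilon:=r^{K/2}$ on the complex ball $\|z\|<4r$.

We also have $\|\hat h-h\|_\rho\le2\epsilon$. So the derivatives of $\hat h-h$ of order at most $m_0+1$ are $O(\rho)$ on $\max|I_j|\le\rho/2$. At a real point $I$ with $\max|I_j|\le8r^2$, let $Q_I$ be the part of degrees $2,\dots,m_0$ of the Taylor series of $\hat h$. As $r\to0$, the polynomial $Q_I$ tends uniformly to the stably steep polynomial of $H$. Moreover,
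$$\nabla\hat h(I+v)-\nabla\hat h(I)=\nabla Q_I(v)+O(|v|_2^{m_0})\qquad(|v|_2\le r^2),$$
uniformly in $r$. Thus (6) holds with $p=m_0-1$, $\xi_0=r^2$ and a constant independent of $r$. Also $\nabla\hat h\to\omega\ne0$.

Apply (F2) with radius $4r$. Its smallness condition holds because $K\to\infty$. For $|t|\le\exp(r^{-aK/2})$, the normalized actions move by at most $c_2r^{aK/2}\le r^3$.

The map $\Psi\circ\Phi$ changes the actions by $O(r^3)$, and its inverse sends $\|z\|\le r$ into $\|z\|<2r$. The theorem follows. ∎

**Proof of Corollary 1.** Write $Q=\sum Q_m$ in homogeneous parts. The frequency $\tilde\omega$ of $H+Q$ is $\omega$ translated by the coefficients of $Q_1$. By the Borel–Cantelli lemma, for almost every $Q_1$ and every $\epsilon>0$ there is $\gamma>0$ with
$$|k\cdot\tilde\omega|\ge\gamma|k|^{1-n}\big(\log(2+|k|)\big)^{-1-\epsilon}\qquad(k\ne0).$$
Therefore $\kappa_{\tilde\omega}(s)\ge cs^{-1/n}|\log s|^{-(1+\epsilon)/n}$ for small $s$.

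Fix such a $Q_1$. As observed in [N, §3], the Birkhoff invariant of degree $m$ is $Q_m$ plus a function of $Q_1,\dots,Q_{m-1}$. This triangular map preserves Lebesgue measure. By (F1), $H+Q$ is stably steep for almost every $(Q_2,\dots,Q_{m_0})$, whatever the higher terms are.

The measure on the Hilbert brick is a product of normalized Lebesgue measures on balls, so the same conclusion holds there. Now apply Theorem A. ∎

## 4. Proof of Theorem B

### 4.1. Reduction to one scale

It suffices to treat $n=3$, since further oscillators can be added without coupling. Write
$$u=(x_1,y_1,x_2,y_2),\qquad I=(I_1,I_2),\qquad J=I_3,\qquad\psi=\theta_3.$$
Let $\mathcal W$ be the Banach space of real functions of $u$ whose Taylor coefficients in $(\zeta,\bar\zeta)$ are absolutely summable. Let $\mathcal X$ be the set of pairs $(f,g)$ of elements of $\mathcal W$ of norm less than $1$, with $f$ even. Put
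$$G=\omega'\cdot I+\tfrac12|I|_2^2+I_1^df(u),\qquad b(J)=\omega_3J+\tfrac12J^2,$$
$$H_{f,g}=\frac{G(u)+b(J)}{1-x_3I_1^d\,g(u)}.$$
These Hamiltonians are analytic on a common neighbourhood of $0$ and have the required expansion.

The energy level $\{H_{f,g}=\mu\}$ is the zero level of
$$\mathcal H_\mu=G(u)+b(J)+\mu\big(x_3I_1^dg(u)-1\big).\tag{7}$$
On this level the two vector fields differ by the factor $1-x_3I_1^dg$, which is close to $1$. So the energy acts as a coupling constant that we are free to choose.

**Proposition 4.** *There is $C=C(\omega,d)$ with the following property. Let $(f_0,g_0)\in\mathcal X$ be polynomials. For all large $j$ there are $(f,g)\in\mathcal X$, tending to $(f_0,g_0)$ as $j\to\infty$, a radius $r$ with $\rho_j\le r^2\le C\rho_j$, and an orbit of $H_{f,g}$ such that*
$$\|z(0)\|<r,\qquad\|z(t)\|>2r\quad\text{for some }0<t<\exp\big(\rho_j^{-CK_j}\big).$$

This implies Theorem B. Indeed, the set $\mathcal O_j$ of pairs admitting such a radius and orbit is open. Polynomials are dense in $\mathcal X$, so $\bigcup_{j\ge j_0}\mathcal O_j$ is dense for every $j_0$. By Baire's theorem, some pair belongs to infinitely many $\mathcal O_j$.

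**Conventions.** We now prove Proposition 4. Drop the index $j$ and put
$$\Lambda=\rho^{-K}.$$
All limits are taken as $j\to\infty$. We have $K\to\infty$ and $K\le\rho^{-1/2}$, so every factor $C^K\rho^{-C}$ is $\Lambda^{o(1)}$. Constants $C$ may change from line to line. They do not depend on $j$ or $(f_0,g_0)$, although the threshold for $j$ may depend on $(f_0,g_0)$.

A function is *tame* if it and each of its derivatives are bounded by $\Lambda^C$, with $C$ depending on the order of the derivative. It is $O_*(\Lambda^{-a})$ if it and each of its derivatives are bounded by $\Lambda^{-a+o(1)}$. Only finitely many derivatives are used.

The vector $v=-\omega_3\omega'/|\omega'|_2^2$ has positive entries. Fix $M_0\ge2$ with $(M_0-1)\min v_i\ge3$, and set
$$\Gamma=8|v|_2+17,\qquad\mathcal J=[M_0\rho,\ 2\Gamma^2M_0\rho].$$
Let $\mathcal J^+$ be the open $\rho$-neighbourhood of $\mathcal J$.

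### 4.2. A pendulum at the resonance

Take $f_1=f_0+K^{-1}(Z_k+Z_{-k})/2$, and let $G_1$ be the corresponding $G$. We may assume $K>\deg f_0$.

If $0<|k'|<K$, then $\det(k,k')\neq0$ because $k$ is primitive. The identity
$$\det(k,k')\,\omega_1=k_2'\,(k\cdot\omega')-k_2\,(k'\cdot\omega')$$
gives $K|k'\cdot\omega'|\ge|\omega_1|-K^2\rho$. Hence $|k'\cdot\omega'|/|k'|\ge|\omega_1|/(2K^2)$, which is much larger than $\rho$.

We can therefore apply Proposition 3 to $G_1$ in two degrees of freedom, with $M\rho$ in place of $\rho$, with $R=1$ and with $\epsilon=2(M\rho)^d$. Here $M$ is a constant so large that all actions used below are less than $M\rho/4$. We obtain an even function
$$G_1\circ\Phi=\hat h(I)+W,\qquad\hat h=\omega'\cdot I+\tfrac12|I|_2^2+O(\rho^d).$$
The map $\Phi$ is now fixed, and we work in its coordinates.

Where $\rho/2\le I_1,I_2\le M\rho/4$, estimate (4) and Cauchy's estimates give $W=O_*(\Lambda^{-1/2})$. Likewise the harmonics $mk$ with $|m|\ge2$ contribute $O_*(\Lambda^{-1})$. By evenness, the harmonics $\pm k$ contribute $\beta(I)\cos(k\cdot\theta)$. Since $\|f'\|=O(\rho^{2d-7})=O(\rho^{d+2})$, and $e^{M\rho K}\le e$,
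$$\beta(I)=I_1^{|k_1|/2}I_2^{|k_2|/2}\big(K^{-1}I_1^d+O(\rho^{d+2})\big)=\Lambda^{-1/2+o(1)}>0.$$

For $J\in\mathcal J^+$, define $I^*(J)$ by
$$k\cdot\nabla\hat h(I^*)=0,\qquad\hat h(I^*)=-b(J).$$
Divide the first equation by $|k|_2$. The rows of the Jacobian are then $k/|k|_2+o(1)$ and $\omega'+o(1)$, which are asymptotically orthogonal. Also $|k\cdot\omega'|/|k|_2\le\sqrt2\rho$. After rescaling the actions by $\rho$, the implicit function theorem gives a solution with
$$|I^*-vJ|_2\le2\rho,\qquad dI^*/dJ=v+o(1).\tag{8}$$
In particular $I_1^*,I_2^*\ge\rho$.

Complete $k$ to a basis $(k,\hat k)$ of $\mathbb Z^2$ with $|\hat k|\le K$. Introduce symplectic coordinates $(q,\phi,p,p')$ by
$$q=k\cdot\theta,\qquad\phi=\hat k\cdot\theta,\qquad I=I^*(J)+pk+p'\hat k.$$
With a suitable sign of $\hat k$,
$$\Omega:=\hat k\cdot\nabla\hat h(I^*)=\frac{|\nabla\hat h(I^*)|_2}{|k|_2}\asymp\frac1K,\qquad a:=k\cdot\nabla^2\hat h(I^*)k\asymp K^2.$$
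Write $\beta=\beta(I^*)$, and put
$$p=\sqrt{\beta/a}\;P\quad(|P|<5),\qquad\lambda=\sqrt{a\beta}/\Omega=\Lambda^{-1/4+o(1)}.$$

Solve $G_1\circ\Phi=-b(J)$ for $p'$, and write the solution as $p'=-\beta\mathcal K/\Omega$. Since $p=O_*(\Lambda^{-1/4})$ and $p'=O_*(\Lambda^{-1/2})$, Taylor's formula gives
$$\mathcal K(q,P,\phi;J)=\tfrac12P^2+\beta^{-1}W(\theta,I^*)+O_*(\Lambda^{-1/4}).$$
Thus $\mathcal K=O_*(1)$, and its average over $\phi$ is $\frac12P^2+\cos q+O_*(\Lambda^{-1/4})$. On this energy level,
$$\frac{dq}{d\phi}=\lambda\,\partial_P\mathcal K,\qquad\frac{dP}{d\phi}=-\lambda\,\partial_q\mathcal K,\qquad\dot\phi=\Omega+O_*(\Lambda^{-1/4}).\tag{9}$$
So the return map to $\phi=0$, acting on $\xi=(q,P)$ with $|P|\le4$, is
$$\mathcal P_J(\xi)=\xi+2\pi\lambda\big[(P,\sin q)+O_*(\Lambda^{-1/4})\big].\tag{10}$$
By evenness, the reflection $q\mapsto-q$ conjugates $\mathcal P_J$ to its inverse.

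The energy equation determines $J$ from $u$. Hence $(q,P,\phi,J)$ are coordinates on an open set of $u$-space, and this change of coordinates and its inverse are tame.

Below we add to $G_1\circ\Phi$ terms $w_1F_1+w_2F_2$, with $F_1,F_2$ even and tame and $|w|\le e^{-\Lambda}$. We keep the same $\Phi,I^*,\beta,\lambda$. The statements about $\mathcal K$, (9) and (10) remain true, with tame dependence on $w$.

### 4.3. Three lemmas

The first lemma is the stable manifold theorem together with Shilnikov's boundary value lemma [Sh], with the uniformity we need.

**Lemma 5.** *(a) The map $\mathcal P_J$ has a hyperbolic fixed point $\xi_*$ near $(0,0)$. For $\sigma=\pm1$, a branch of its unstable manifold first crosses $|q-\pi|\le1$ as a graph $P=U_\sigma(q)$, which is $o(1)$-close to $2\sigma\sin(q/2)$ together with its $q$-derivatives. The graph $P=U_\sigma(2\pi-q)$ lies in the stable manifold.*

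*The homoclinic orbit $\xi^\sigma_m=\mathcal P_J^m(\pi,U_\sigma(\pi))$ is uniformly $o(1)$-close to the pendulum's separatrix solution at the times $2\pi\lambda m$. Both $\xi_*$ and $U_\sigma$ depend tamely on $(J,w)$. The difference $\xi^\sigma_m-\xi_*$ and its $J$-derivatives are $O(\Lambda^Ce^{-|m|/\Lambda})$.*

*(b) Let $\ell\ge\Lambda^2$, let $\sigma,\bar\sigma\in\{\pm1\}$ and let $q,\bar q\in[\pi-1,\pi+1]$. There is an orbit $\xi_0,\dots,\xi_\ell$ in $|P|\le3$, smooth in $(q,\bar q)$, with*
$$\xi_0=\big(q,\ U_\sigma(2\pi-q)+\epsilon_0(q,\bar q)\big),\qquad\xi_\ell=\big(\bar q,\ U_{\bar\sigma}(\bar q)+\epsilon_1(q,\bar q)\big),$$
$$\|\epsilon_0\|_{C^1},\ \|\epsilon_1\|_{C^1}\le e^{-\ell/\Lambda},\qquad|\partial_{(q,\bar q)}\xi_m|\le C.$$
*For $q=\bar q=\pi$, the point $\xi_m$ is within $e^{-\ell/\Lambda}$ of $\xi_m^\sigma$ if $m\le\ell/2$, and of $\xi^{\bar\sigma}_{m-\ell}$ if $m\ge\ell/2$.*

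*Proof.* Let $N=\lceil1/(2\pi\lambda)\rceil$, held locally constant when parameters vary. Formula (10) is a perturbed Euler scheme for the pendulum. By the discrete Gronwall inequality, near the separatrices the iterates $\mathcal P_J^m$ with $|m|\le2N$ are $o(1)$-close, with their $\xi$-derivatives, to the pendulum flow at time $2\pi\lambda m$. Their parameter derivatives are tame.

So $\mathcal P_J^N$ is a small perturbation of one fixed map, and the stable manifold theorem applies with uniform constants. Its usual proof finds the orbits converging to $\xi_*$ by the implicit function theorem in an exponentially weighted sequence space. The linearized operator has a uniformly bounded inverse, so differentiation gives tame parameter derivatives. The decay rate is $e^{-c\lambda|m|}\le e^{-|m|/\Lambda}$. The formula for the stable graph follows from reversibility. This proves (a).

For (b), group the iterates into blocks of length between $N$ and $2N$. For the first half of the time, follow the forward orbit of $(q,U_\sigma(2\pi-q))$. For the second half, follow the orbit ending at $(\bar q,U_{\bar\sigma}(\bar q))$. This is a pseudo-orbit with one jump, of size $O(e^{-c\lambda\ell})$, near $\xi_*$.

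On the first half, split the tangent plane into the tangent of the stable manifold and the forward image of the initial vertical line. On the second half, use the backward image of the final vertical line and the tangent of the unstable manifold. All but boundedly many blocks lie in a fixed small neighbourhood of $\xi_*$. So these splittings are uniformly hyperbolic, and they match in the middle up to an exponentially small error.

Fixing $q$ and $\bar q$ means, for the linearized equation, that the stable component vanishes at the start and the unstable component vanishes at the end. This linear problem is solved by geometric series. Its inverse is bounded in the supremum norm, uniformly in $\ell$.

The implicit function theorem gives a locally unique true orbit within $O(e^{-c\lambda\ell})$ of the pseudo-orbit. Its first and second derivatives in $(q,\bar q)$ are uniformly bounded. Interpolation between $C^0$ and $C^2$ gives $\|\epsilon_i\|_{C^1}=O(e^{-c\lambda\ell/2})$. Since $\lambda\Lambda\to\infty$, the stated bounds follow. ∎

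**Lemma 6 (approximation).** *Let $F(q,P,\phi,J)$ be tame, with compact support in $\{|P|<5,\ J\in\mathcal J^+\}$, and let $A>0$ be a constant. There is $\tilde F\in\mathcal W$, even if $F$ is even, such that $\|\tilde F\|_{\mathcal W}\le\exp(\Lambda^C)$, and such that $(I_1^d\tilde F)\circ\Phi$ is tame and within $\Lambda^{-A}$ of $F$ in $C^3$.*

*Proof.* Extend $I_1^{-d}\cdot(F\circ\Phi^{-1})$ by zero to a tame function on $\mathbb R^4$. Let $\tilde F$ be its convolution with the Gaussian of variance $t^2$.

Convolution preserves evenness and does not increase real $C^m$ norms. The $C^3$ error is at most $t\Lambda^C$. The function $\tilde F$ is entire, and it is bounded by $\Lambda^Ce^{C/t^2}$ on the polydisc of radius $2$. Take for $t$ a sufficiently large power of $1/\Lambda$, and apply Cauchy's estimates. ∎

**Lemma 7 (avoidance).** *Let $w_0\le e^{-\Lambda}$. Let $S(J,w)\in\mathbb R^2$ be tame for $J$ in a subinterval of $\mathcal J$ and $w\in\mathbb R^2$ with $|w|\le w_0$. Assume $\|\partial_wS(J,0)^{-1}\|\le\Lambda^C$. Then, outside a set of $w$ of area $o(w_0^2)$, we have $|S(J,w)|\ge w_0^3$ for all $J$.*

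*Proof.* Since $w_0\Lambda^C\to0$ for every $C$, we have $|S(J,w)-S(J,w')|\ge\Lambda^{-C}|w-w'|$ on the disc.

Take a $w_0^3$-net of at most $w_0^{-3}$ values of $J$. Each exceptional $w$ satisfies $|S(J,w)|\le\Lambda^Cw_0^3$ at some point $J$ of the net. For a given point of the net, these $w$ form a set of diameter at most $\Lambda^Cw_0^3$. The total area is therefore at most $\Lambda^Cw_0^3=o(w_0^2)$. ∎

### 4.4. Splitting a separatrix at every energy

Let $s_\sigma(J)=\partial_qU_\sigma(\pi;J)$. The slopes of the unstable and stable graphs at $\xi_0^\sigma$ are $s_\sigma$ and $-s_\sigma$. We arrange that $s_+$ and $s_-$ are never both too small.

Let $\chi_0\ge0$ be a smooth even cutoff supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. For $0<q<2\pi$ and $|\phi|<\pi$, put
$$\Theta_\sigma=\chi_0(\phi)\,\chi_0\Big(\frac{q-\pi}{3\lambda}\Big)\,\chi_0(P-2\sigma)\,\chi_*(J),$$
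where $\chi_*$ is a tame cutoff supported in $\mathcal J^+$ and equal to $1$ near $\mathcal J$.

Let $q_\sigma(\phi;J)$, for $\phi\in\mathbb R$, be the $q$-component of the solution of (9) through $\xi_0^\sigma$. Near $q=\pi$ we have $dq_\sigma/d\phi=2\sigma\lambda(1+o(1))$. So this solution meets the support of $\Theta_\sigma$ only during the single passage $|\phi|\le1$. For $J\in\mathcal J$ we have $\Theta_\sigma=1$ along it when $|\phi|\le\frac12$. The other homoclinic solution and the periodic solution miss the support.

Define
$$F_\sigma=\tfrac12\,\Theta_\sigma\cdot\big(q-q_\sigma(\phi;J)\big)^2.$$
This function is tame. It is even because $q_\sigma(-\phi)=2\pi-q_\sigma(\phi)$.

It vanishes to second order on the homoclinic solutions, so adding $wF_\sigma$ to the Hamiltonian does not change them. It changes only the variational equation along $q_\sigma$, for $|\phi|\le1$. There, $d(\delta P)/d\phi$ gains the term
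$$-w\,(1+o(1))\,\lambda\beta^{-1}\Theta_\sigma\,\delta q.$$
The unstable direction at $\phi=-1$ is unchanged and has slope $o(1)$. The unperturbed fundamental matrix on $[-1,0]$ is $\mathrm{Id}+o(1)$. Hence, at $w=0$,
$$\partial_ws_\sigma=-(1+o(1))\frac\lambda\beta\int_{-1}^0\Theta_\sigma\,d\phi,\qquad\partial_ws_{-\sigma}=0.$$
Since $\lambda/\beta\to\infty$, the derivative of $(s_+,s_-)$ in the directions $(F_+,F_-)$ is diagonal, with entries of modulus at least $1$.

By the proof of Lemma 5(a), the first variation of $s_\sigma$ in any even direction $F$ is linear in $F$ and bounded by $\Lambda^C\|F\|_{C^3}$. Replace $F_\pm$ by the approximations of Lemma 6, with $A$ large. The inverse of the derivative then has norm at most $2$.

Choose $w_0=\exp(-\Lambda^C)$ with $w_0\|\tilde F_\pm\|_{\mathcal W}\to0$, and apply Lemma 7 to $S=(s_+,s_-)$. We obtain an even function
$$f=f_1+w_1\tilde F_++w_2\tilde F_-,\qquad\|f-f_0\|_{\mathcal W}\to0,$$
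such that
$$\max_\sigma|s_\sigma(J)|\ge\exp(-\Lambda^C)\qquad\text{for all }J\in\mathcal J.\tag{11}$$
From now on $f$ is fixed, and all objects refer to it.

### 4.5. The coupling

Put $\hat g=(I_1^dg)\circ\Phi$, which will always be tame, and $\nu=\omega_3+J$. On $\{\mathcal H_\mu=0\}$ use the coordinates $(q,P,\phi,J,\psi)$, solving the energy equation for $p'$ as before.

Since $x_3=\sqrt{2J}\cos\psi$, we have $\dot J=\mu\sqrt{2J}\,\hat g\sin\psi$. For $|\mu|\le e^{-\Lambda}$, the return map to $\phi=0$ is tame in all variables, including $\mu$. It has the form
$$\begin{aligned}\xi&\mapsto\mathcal P_J(\xi)+O(\mu\Lambda^C),\\ \psi&\mapsto\psi+\alpha(\xi,J)+O(\mu\Lambda^C),\\ J&\mapsto J+\mu\operatorname{Im}\big(B(\xi,J)e^{i\psi}\big)+O(\mu^2\Lambda^C).\end{aligned}\tag{12}$$
Here, with $u(t)$ the uncoupled solution starting at $\xi$ and $t_1$ its return time,
$$\alpha=\nu t_1,\qquad B=\sqrt{2J}\int_0^{t_1}\hat g(u(t))e^{i\nu t}\,dt.$$

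**A non-resonant interval.** Let $\alpha_*(J)=\alpha(\xi_*,J)$. By (9), $\alpha_*=2\pi\nu/\Omega+O_*(\Lambda^{-1/4})$. By (8),
$$\frac d{dJ}\log\Big|\frac\nu\Omega\Big|=\frac1{\omega_3}+\frac{\omega_3}{|\omega'|_2^2}+o(1),$$
and the limit is nonzero. So $\nu/\Omega$ is monotone on $\mathcal J$, with derivative of order $K$ and total variation $O(K\rho)=o(1)$.

The set where $\operatorname{dist}(\alpha_*,\pi\mathbb Z)<\rho^2$ therefore lies in a single interval of length $O(\rho^2)$. It follows that for $J_*=M_0\rho$ or for $J_*=2\Gamma M_0\rho$,
$$\operatorname{dist}(\alpha_*(J),\pi\mathbb Z)\ge\rho^2\qquad\text{on }\mathcal J':=[J_*,\Gamma J_*].\tag{13}$$

**Melnikov sums.** For $J\in\mathcal J'$, omitted from the notation, set
$$B_0=\frac{B(\xi_*)}{e^{i\alpha_*}-1},\qquad\tilde B(\xi)=B(\xi)-B_0\big(e^{i\alpha(\xi)}-1\big).$$
These are tame by (13), and $\tilde B(\xi_*)=0$. Define phases by $\alpha_0^\sigma=0$ and $\alpha^\sigma_{m+1}-\alpha^\sigma_m=\alpha(\xi^\sigma_m)$. Put
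$$A_\sigma^+=\sum_{m\ge0}\tilde B(\xi_m^\sigma)e^{i\alpha_m^\sigma},\qquad A_\sigma^-=\sum_{m<0}\tilde B(\xi_m^\sigma)e^{i\alpha_m^\sigma},\qquad A_\sigma=A^+_\sigma+A_\sigma^-.$$
By Lemma 5(a), these sums are tame functions of $J$. They are real-linear in $\hat g$ and bounded by $\Lambda^C\|\hat g\|_{C^1}$.

Since $\omega_3\neq0$, we can fix real $\chi_1,\chi_2\in C_c^\infty(\mathbb R)$ with
$$\int\chi_1(t)e^{i\omega_3t}dt=1,\qquad\int\chi_2(t)e^{i\omega_3t}dt=i.$$
Consider the tame test functions $\hat g_l=\chi_l(\phi/\Omega)(\Theta_++\Theta_-)$, for $l=1,2$.

They vanish on the periodic solution, so for them $B_0=0$. Along either homoclinic solution they are nonzero only during one passage, where $\phi/\Omega=t+o(1)$ and $\Theta_++\Theta_-=1$. Hence, for both signs $\sigma$,
$$A_\sigma[\hat g_1]=\sqrt{2J}\,(1+o(1)),\qquad A_\sigma[\hat g_2]=\sqrt{2J}\,(i+o(1)).$$

Let $\tilde g_1,\tilde g_2$ be their approximations from Lemma 6, with $A$ large. Put $g=g_0+w_1\tilde g_1+w_2\tilde g_2$, where $|w|\le w_0=\exp(-\Lambda^C)$ and $w_0\|\tilde g_l\|_{\mathcal W}\to0$. Apply Lemma 7 to $S=A_\sigma\in\mathbb C$ for both signs, and choose $w$ outside the two exceptional sets.

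Then $\|g-g_0\|_{\mathcal W}\to0$. Together with (11), we obtain a number $\delta=\exp(-\Lambda^C)\le e^{-\Lambda}$ such that
$$\max_\sigma|s_\sigma(J)|\ge\delta,\qquad\min_\sigma|A_\sigma(J)|\ge\delta\qquad(J\in\mathcal J').\tag{14}$$

### 4.6. The drifting orbit

Put $L=\lceil\Lambda^2\log(1/\delta)\rceil\le\Lambda^C$. For $\ell\ge L$ we have $e^{-\ell/(2\Lambda)}\le\delta^6$.

One return is tame. So there is $E=\exp(\Lambda^C)\ge\delta^{-6}$ bounding the first and second derivatives of up to $2L$ successive returns, with respect to the initial point and $\mu$. Fix
$$\mu=E^{-6}.$$
Consider an uncoupled orbit segment in $\{|P|\le3,\ J\in\mathcal J'\}$ with at most $2L$ returns. A coupled orbit starting within $\sqrt\mu$ of it stays within $C\sqrt\mu E\le\delta^6$ of it. In particular it stays in the domain of our coordinates.

Call a $C^1$ curve $q\mapsto(q,P(q),J(q),\psi(q))$, defined for $|q-\pi|\le\delta^2$, *admissible of type $\sigma$* if $J(q)\in\mathcal J'$ and, with $J_0=J(\pi)$,
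$$|s_\sigma(J_0)|\ge\delta/2,\qquad\|P-U_\sigma(\cdot\,;J_0)\|_{C^1}\le\delta^4,\qquad|J'|\le\sqrt\mu,\qquad|\psi'|\le\delta^{-1}.$$
Define the corrected action
$$\mathcal I_\sigma(J,\psi)=J+\mu\operatorname{Im}\big[(A_\sigma^+(J)-B_0(J))e^{i\psi}\big]=J+O(\mu\Lambda^C).$$

**Lemma 8.** *Take an admissible curve of type $\sigma$ with $\frac32J_*\le J_0\le(\Gamma-1)J_*$. There are $\ell\in[L,2L]$, a sign $\bar\sigma$, and a subarc whose image under $\ell$ returns is admissible of type $\bar\sigma$. Every point of the subarc and its image satisfy*
$$\mathcal I_{\bar\sigma}(\bar J,\bar\psi)-\mathcal I_\sigma(J,\psi)\ge\mu\delta/4.$$

*Proof.* By (14), choose $\bar\sigma$ with $|s_{\bar\sigma}(J_0)|\ge\delta$. For now, let $\ell\in[L,2L]$ be arbitrary.

*Step 1: the image curve.* First consider the *frozen* problem, in which $\mu$ is replaced by $0$ and $J(q)$ by $J_0$. For $|t-\pi|\le2\delta^2$, use Lemma 5(b) with $\bar q=t$ and solve
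$$P(q)-U_\sigma(2\pi-q)-\epsilon_0(q,t)=0.$$
The left side is $O(\delta^4)$ at $q=\pi$. Its $q$-derivative is $2s_\sigma(J_0)+O(\delta^2)$, which has modulus at least $\delta/2$. Its $t$-derivative is at most $\delta^6$ in modulus. So there is a solution $q(t)=\pi+O(\delta^3)$, with $|q'(t)|\le\delta^4$.

Let $(\xi_m,J_0,\psi_m)$ be the frozen orbit starting at the parameter $q(t)$. Then
$$\xi_\ell=\big(t,\ U_{\bar\sigma}(t)+O_{C^1}(\delta^6)\big),\qquad\psi_\ell=\psi(q(t))+\sum_{m<\ell}\alpha(\xi_m).$$
By Lemma 5(b), $|d\psi_\ell/dt|\le\Lambda^C\le1/(2\delta)$.

As functions of $t$, the true and frozen initial points have derivatives bounded by $1$, and they differ by at most $\sqrt\mu$ in $C^1$. Their images therefore differ by at most $C\sqrt\mu E\le\delta^6$ in $C^1$. Since $J$ is conserved when $\mu=0$, we also have
$$|\bar J-J_0|\le\sqrt\mu,\qquad|d\bar J/dt|\le\delta^4\sqrt\mu+C\mu E\le\tfrac12\sqrt\mu.$$
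So the true image contains a graph over $|\bar q-\pi|\le\delta^2$. This graph is admissible of type $\bar\sigma$, because changing $J_0$ by $\sqrt\mu$ changes $U_{\bar\sigma}$ by at most $\sqrt\mu\Lambda^C$ in $C^1$.

*Step 2: the change of action.* By (12) and the closeness of the true and frozen orbits,
$$\bar J-J=\mu\operatorname{Im}\sum_{m<\ell}B(\xi_m)e^{i\psi_m}+O(\mu\delta^2\Lambda^C).$$
By Lemma 5(b), up to errors $O(\delta^2\Lambda^C)$,
$$(\xi_m,\psi_m)=\begin{cases}(\xi_m^\sigma,\ \psi_0+\alpha_m^\sigma),&m\le\ell/2,\\ (\xi^{\bar\sigma}_{m-\ell},\ \psi_\ell+\alpha^{\bar\sigma}_{m-\ell}),&m\ge\ell/2.\end{cases}\tag{15}$$
Also,
$$B(\xi_m)e^{i\psi_m}=\tilde B(\xi_m)e^{i\psi_m}+B_0(e^{i\psi_{m+1}}-e^{i\psi_m}).$$
The last terms telescope, and the tails of the Melnikov sums are $O(\delta^6\Lambda^C)$. Hence
$$\sum_{m<\ell}B(\xi_m)e^{i\psi_m}=(A_\sigma^+-B_0)e^{i\psi_0}+(A^-_{\bar\sigma}+B_0)e^{i\psi_\ell}+O(\delta^2\Lambda^C).$$
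Substituting into the definition of $\mathcal I$ gives
$$\mathcal I_{\bar\sigma}(\bar J,\bar\psi)-\mathcal I_\sigma(J,\psi)=\mu\operatorname{Im}\big(A_{\bar\sigma}(J_0)e^{i\psi_\ell}\big)+o(\mu\delta).\tag{16}$$

*Step 3: the choice of $\ell$.* By (15), and since $|\psi(q)-\psi(\pi)|\le\delta$,
$$\psi_\ell=\psi(\pi)+\ell\alpha_*+\sum_{m\ge0}\big(\alpha(\xi_m^\sigma)-\alpha_*\big)+\sum_{m<0}\big(\alpha(\xi_m^{\bar\sigma})-\alpha_*\big)+o(1).$$
So the argument of $A_{\bar\sigma}(J_0)e^{i\psi_\ell}$ is $\varphi+\ell\alpha_*+o(1)$, where $\varphi$ depends neither on $\ell$ nor on the point of the subarc.

Put $S_\ell=\sin(\varphi+\ell\alpha_*)$. By (13), and since $L\rho^2\to\infty$, the averages of $S_\ell$ and $S_\ell^2$ over $L\le\ell\le2L$ tend to $0$ and $\frac12$. The average of $(S_\ell+1)(S_\ell-\frac13)$ therefore tends to $\frac16$. Hence $S_\ell>\frac13$ for some $\ell$. For this $\ell$, the claim follows from (14) and (16). ∎

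**End of the proof of Proposition 4.** Start from the admissible curve
$$J\equiv2J_*,\qquad\psi\equiv0,\qquad P=U_\sigma(q;2J_*),$$
with $\sigma$ chosen by (14). Apply Lemma 8 repeatedly.

The corrected action increases by at least $\mu\delta/4$ at each step and differs from $J$ by $O(\mu\Lambda^C)$. So $J_0$ stays above $\frac32J_*$, and it exceeds $(\Gamma-1)J_*$ after at most $4/(\mu\delta)$ steps. Taking preimages, we obtain an orbit going from $J=2J_*$ to $J>(\Gamma-1)J_*$.

Each return takes time $O(K)$. The total time, for $\mathcal H_\mu$ and hence for $H_{f,g}$, is at most
$$CKL/(\mu\delta)<\exp(\Lambda^C)=\exp(\rho^{-CK}).$$

By (8), the initial values of $I_1,I_2,I_3$ in the original coordinates are at most $(2|v|_2+3)J_*$. Put $r^2=2(2|v|_2+4)J_*$. Then $\rho\le r^2\le C\rho$ and $\|z(0)\|<r$. At the final time,
$$\|z\|^2>2(\Gamma-1)J_*=4r^2.$$
This proves Proposition 4, and with it Theorem B. ∎

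## 5. Proof of Corollary 2

Take $\omega_1=1$, and choose an irrational $\omega_2>0$ whose continued fraction denominators satisfy $q_{j+1}\asymp q_j^\tau$. Then $\omega'\in\mathrm{DC}(\tau)$. The convergents give primitive vectors $k^{(j)}$ with $\rho_j\asymp K_j^{-\tau-1}$. Since $\tau>1$, we have $K_j^2\rho_j\to0$.

We claim that $\omega=(\omega',\omega'')$ lies in $\mathrm{DC}(\tau)$ for almost every $\omega''\in[-2,-1]^{n-2}$. Write $k=(k_1,k_2,k'')$ with $k''\neq0$. The set of $\omega''$ with $|k\cdot\omega|<|k|^{-\tau}$ has measure $O(|k|^{-\tau}/|k''|)$. For given $(k_2,k'')$, it is nonempty for only $O(|k''|)$ values of $k_1$. The sum of these measures is thus at most
$$C\sum_{m\in\mathbb Z^{n-1}\setminus\{0\}}|m|^{-\tau},$$
which is finite because $\tau>n-1$. The Borel–Cantelli lemma proves the claim.

Apply Theorem B to such an $\omega$. Since $K_j\asymp r_j^{-2/(\tau+1)}$, the lower limit in Corollary 2 is finite. The twist is positive definite, so $H$ is stably steep, and Theorem A shows that the lower limit is positive. ∎

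## References

[B] A. Bounemoura, *Generic super-exponential stability of invariant tori in Hamiltonian systems*, Ergodic Theory Dynam. Systems 31 (2011).

[BFN] A. Bounemoura, B. Fayad, L. Niederman, *Double exponential stability for generic real-analytic elliptic equilibrium points*, arXiv:1509.00285. Published in two parts: *Super-exponential stability for generic real-analytic elliptic equilibrium points*, Adv. Math. 366 (2020), and *Nekhoroshev estimates for steep real-analytic elliptic equilibrium points*, Nonlinearity 33 (2020).

[EGC] C. Efthymiopoulos, A. Giorgilli, G. Contopoulos, *Nonconvergence of formal integrals II: improved estimates for the optimal order of truncation*, J. Phys. A 37 (2004).

[F] B. Fayad, *Lyapunov unstable elliptic equilibria*, J. Amer. Math. Soc. 36 (2023).

[FK] B. Fayad, R. Krikorian, *Some questions around quasi-periodic dynamics*, arXiv:1809.10375.

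[FPSS] B. Fayad, J. Paradela, M. Saprykina, T. M. Seara, *On the density of Lyapunov unstable elliptic equilibria*, arXiv:2609.03722.

[FS] B. Fayad, D. Sauzin, *KAM tori are no more than sticky*, arXiv:1812.04163.

[GDFGS] A. Giorgilli, A. Delshams, E. Fontich, L. Galgani, C. Simó, *Effective stability for a Hamiltonian system near an elliptic equilibrium point, with an application to the restricted three body problem*, J. Differential Equations 77 (1989).

[GT] V. Gelfreich, D. Turaev, *Arnold diffusion in a priori chaotic symplectic maps*, Comm. Math. Phys. 353 (2017).

[K] R. Krikorian, *On the divergence of Birkhoff normal forms*, Publ. Math. IHÉS 135 (2022).

[M] R. Moeckel, *Generic drift on Cantor sets of annuli*, Contemp. Math. 292 (2002).

[MG] A. Morbidelli, A. Giorgilli, *Superexponential stability of KAM tori*, J. Stat. Phys. 78 (1995).

[N] L. Niederman, *Effective generic super-exponential stability of elliptic fixed points for symplectic vector fields*, arXiv:1210.7855; see also Regul. Chaotic Dyn. 18 (2013), 719–731.

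[Sh] L. P. Shilnikov, *On a Poincaré–Birkhoff problem*, Math. USSR-Sb. 3 (1967).

[St] L. Stolovitch, *A KAM phenomenon for singular holomorphic vector fields*, Publ. Math. IHÉS 102 (2005).

[Z] E. Zehnder, *Homoclinic points near elliptic fixed points*, Comm. Pure Appl. Math. 26 (1973).
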